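\documentclass[aps,prb,onecolumn,amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Qm}{\mathsf{Q}}

\begin{document}

\title{Exact reorientation line and incommensurate T=0 states of ultrathin ferromagnetic films with perpendicular anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the ground states of the square lattice Heisenberg model with exchange, dipolar interactions and perpendicular anisotropy, without any restriction on the spin configurations. We first find the exact region occupied by the in-plane ferromagnet, and with it the spin reorientation transition (SRT) line. We then solve the canted regime at a small distance $\varepsilon$ above that line. In any compact interval of exchange to dipolar ratios larger than $1.025$, outside a set whose measure vanishes with $\varepsilon$, we determine all the ground states. They are straight Bloch stripes parallel to a lattice axis, with an almost sinusoidal profile and an irrational period. For these couplings no periodic configuration is a ground state. In particular, the stripes of integer width used in variational phase diagrams are not. The derivations are rigorous.
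\end{abstract}

\maketitle

\section{Introduction}

Ultrathin ferromagnetic films with perpendicular anisotropy are a standard example of pattern formation by competing interactions. Exchange favors a uniform magnetization. The dipolar interaction favors either in-plane order or alternating perpendicular domains, and the anisotropy decides between the two. The usual lattice description of this competition is
\begin{equation}
{\cal H}=-\delta\sum_{<i,j>}\vec S_i\cdot\vec S_j+\sum_{(i,j)}\left[\frac{\vec S_i\cdot\vec S_j}{r_{ij}^3}-3\,\frac{(\vec S_i\cdot\vec r_{ij})(\vec S_j\cdot\vec r_{ij})}{r_{ij}^5}\right]-\eta\sum_i(S_i^z)^2 .
\label{H}
\end{equation}
The $\vec S_i$ are unit vectors on the square lattice. The first sum runs over nearest neighbor pairs and the second over all distinct pairs. The exchange $\delta$ and the anisotropy $\eta$ are measured in units of the dipolar coupling.

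Yafet and Gyorgy \cite{YG} showed, in a continuum approximation, that the in-plane ferromagnet gives way to a modulated state at a spin reorientation transition (SRT). This instability and the weakly modulated states that follow it have also been studied by spin wave and micromagnetic methods \cite{EM,Politi,CTT}. The zero temperature phase diagram of Eq.~(\ref{H}) was computed by Pigh\'{\i}n, Billoni, Stariolo and Cannas \cite{PBSC}. As $\eta$ grows they found a planar ferromagnet, a canted regime with a nearly sinusoidal profile, saturated stripes and Ising stripes. They assumed that the magnetization varies along one lattice axis and has no component along that axis (Bloch profiles). Their lattice calculation also assumed that $S^z$ changes sign after an integer number $h$ of sites, and it used trial shapes for the walls.

Results free of such assumptions concern mostly discrete spins or sharp interfaces. Striped ground states have been established for in-plane dipoles with four orientations \cite{GLL}, for Ising spins with interactions that decay faster than the dipolar one \cite{GS}, and for the dipolar Ising model among configurations with straight walls \cite{FG}. Reggiani recently proved that lamellae minimize the sharp interface Ohta--Kawasaki and Yukawa energies \cite{Reg1,Reg2}. For continuous spins, the scaling of the minimum energy is known in the micromagnetic model \cite{KMN}, and spirals are exact ground states when the interaction is isotropic in spin space \cite{GLL}. As stressed in Ref.~\cite{GLL}, the argument for spirals fails in the presence of anisotropy. To our knowledge, no canted stripe state of Eq.~(\ref{H}) has been shown to be a ground state.

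In this work we minimize Eq.~(\ref{H}) over all configurations. We obtain the exact boundary of the planar ferromagnet, and the exact ground states for most couplings in the adjacent part of the canted regime. There, straight Bloch profiles turn out to be correct, while the assumption of an integer width does not. Incommensurate phases are familiar from mean field Ising models with competing couplings and from Frenkel--Kontorova chains \cite{Bak,ALD}, and quasi-periodic equilibria can be constructed by Kolmogorov--Arnold--Moser (KAM) methods \cite{LM,dlL}. The known argument that makes such equilibria ground states requires ferromagnetic couplings \cite{SdlL}, so it is not available here. Our main step replaces it by a sharp lower bound on the energy of an arbitrary two dimensional configuration. The technical parts are given in three appendices.

\section{Zero temperature phase diagram}

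We work on the infinite lattice, with sites $r=(x,y)$ and unit vectors $e_1,e_2$. A \emph{state} is a translation invariant probability distribution of configurations, and a \emph{ground state} is a state of minimum energy per spin. A periodic configuration defines a state by averaging over its translates. Since the couplings are absolutely summable, the minimum is the thermodynamic limit of the ground state energy per spin.

We write $\E$ and $\Prob$ for averages and probabilities in a state. For fields $f,g$ that depend covariantly on the configuration, $(f,g)=\E\bar fg$ and $\|f\|^2=(f,f)$. A function $\psi(k)$ on the Brillouin zone acts on fields as a Fourier multiplier, $e^{ik_i}$ being the shift by $e_i$. Wave vectors and their distances are taken modulo $2\pi$. On the axis we abbreviate $\psi(q)=\psi(q,0)$, and $\psi'$ is the derivative along it. We also put $\nabla_if(r)=f(r+e_i)-f(r)$ and $s_i=1-\cos k_i$, so that $(f,s_if)=\frac12\|\nabla_if\|^2$.

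Let $u=S^z$ and $\vec M=(S^x,S^y)$. Using $|\vec M|^2=1-u^2$, the energy per spin relative to the planar ferromagnet is
\begin{equation}
\En=(u,(\omega-\eta)u)+(\vec M,\Qm\vec M),
\label{energy}
\end{equation}
where, with $\eta_0=\frac34\sum_{r\ne0}|r|^{-3}=6.775\ldots$,
\begin{align}
\omega(k)&=\eta_0+\delta(s_1+s_2)-\frac12\sum_{r\ne0}\frac{1-\cos k\cdot r}{|r|^3},\\
\Qm(k)&=\delta(s_1+s_2)\mathbf 1-\frac12\sum_{r\ne0}(1-\cos k\cdot r)\left[\frac{\mathbf 1}{|r|^3}-3\,\frac{r\otimes r}{|r|^5}\right].
\end{align}
Two rapidly decreasing sequences, given by modified Bessel functions, will appear:
\begin{equation}
b_x=8\pi\sum_{n\ge1}\frac nxK_1(2\pi nx),\qquad g_x=16\pi^2\sum_{n\ge1}n^2K_0(2\pi nx),\qquad x\ge1 .
\end{equation}
They define the couplings
\begin{equation}
\delta_0=\sum_{x\ge1}x^2g_x=0.146\ldots,\qquad \delta_1=1-\sum_{x\ge1}(-1)^xx^2b_x=1.024\ldots
\end{equation}
The only numerical information used below is $\delta_1>1$, $\delta_0<0.15$ and $\delta_0-g_1<8\times10^{-4}$. The last two bounds follow from $K_0(z)<(\pi/2z)^{1/2}e^{-z}$.

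In Appendix \ref{A} we prove the following properties.

(i) The matrix $\Qm$ is bounded below by a short range scalar interaction,
\begin{equation}
\Qm(k)\ge Q(k)\mathbf 1,\qquad Q(k)=\delta(s_1+s_2)-\frac12\sum_{r\ne0}{\cal C}(r)(1-\cos k\cdot r).
\label{Qdef}
\end{equation}
Here ${\cal C}>0$ has the symmetry of the lattice, and $\sum_y{\cal C}(x,y)=g_x$ for $x\ge1$. On the axis $k_2=0$ we have $\Qm_{yy}=Q$ and $\Qm_{xy}=0$, while $\Qm_{xx}>Q$ if $k_1\ne0$. Moreover,
\begin{equation}
Q(k)\ge(\delta-\delta_0)(s_1+s_2),\qquad Q(q)\le(\delta-g_1)(1-\cos q).
\label{Qbounds}
\end{equation}

(ii) The function $\omega$ is smooth for $k\neq0$, and $\omega+\pi|k|$ is smooth near $k=0$. On the axis, for $|q|\le\pi$,
\begin{equation}
\omega(q)=\eta_0+\delta(1-\cos q)-\pi|q|+\frac{q^2}2-\sum_{x\ge1}b_x(1-\cos qx).
\label{axis}
\end{equation}

(iii) Let $\eta_c(\delta)=\min_k\omega(k)$. The function
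\begin{equation}
\delta_q=\frac{\pi-q+\sum_{x\ge1}xb_x\sin qx}{\sin q},\qquad 0<q<\pi,
\label{deltaq}
\end{equation}
decreases from $\infty$ to $\delta_1$ with nonzero derivative. For $\delta=\delta_q$, the minima of $\omega$ are exactly the four points $\pm p_1,\pm p_2$, where $p_j=qe_j$. The difference
\begin{equation}
L(k)=\big[\omega(k)-\eta_c\big]_{\delta=\delta_q}
\end{equation}
is bounded above and below by positive multiples of the squared distance from $k$ to those points. For $\delta\le\delta_1$ the minimum is attained on the zone edge $k_1=\pi$.

These properties fix the extent of the planar phase.

\medskip\noindent\textbf{Result 1.} \emph{The planar ferromagnet is a ground state if and only if $\delta\ge\delta_0$ and $\eta\le\eta_c(\delta)$. If both inequalities are strict, every ground state is concentrated on uniform in-plane configurations.}\medskip

Indeed, as in the method of Luttinger and Tisza \cite{LT}, Eqs.~(\ref{energy})--(\ref{Qbounds}) give
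\begin{equation}
\En\ge(\eta_c-\eta)\|u\|^2+\tfrac12(\delta-\delta_0)\sum_i\|\nabla_i\vec M\|^2 .
\label{LTbound}
\end{equation}
This proves the sufficiency and the uniqueness. For the converse, let $f=t\cos(k\cdot r+\varphi)$, with $t$ small and a uniformly distributed phase $\varphi$. If $\eta>\eta_c$, take $k$ at a minimum of $\omega$. The state $(0,\sqrt{1-f^2},f)$ then has $\En=t^2(\eta_c-\eta)/2+O(t^4)<0$. If $\delta<\delta_0$, take $k=(q,0)$ with $q$ small, so that $Q(q)=(\delta-\delta_0)q^2/2+O(q^4)<0$. The state $(\sqrt{1-f^2},f,0)$ then has $\En=t^2Q(q)/2+O(t^4)<0$.

For $\delta>\delta_1$ the SRT line is therefore given in parametric form by $\delta=\delta_q$ and $\eta=\omega(q)$. For large $\delta$,
\begin{equation}
\eta_c(\delta)=\eta_0-\frac{\pi^2}{2\left(\delta+1-\sum_xx^2b_x\right)}+O(\delta^{-3}).
\label{largedelta}
\end{equation}
The continuum line is $\eta_0-\pi^2/2\delta$. The shift of $\delta$ by about $0.975$ is the leading correction to it, and it is important at the small values of $\delta$ where Ref.~\cite{PBSC} found the continuum line inaccurate.

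Now consider the other side of the line, $\eta=\eta_c(\delta)+\varepsilon$. The bound (\ref{LTbound}) is of order $\varepsilon$ there, whereas the true energy is generically of order $\varepsilon^2$. Let $\kappa$ be the value of $Q(2q)$ at $\delta=\delta_q$.

\medskip\noindent\textbf{Result 2.} \emph{Fix a compact interval $I\subset(\delta_1,\infty)$ and a small $\gamma>0$. For every sufficiently small $\varepsilon>0$ there is a compact set $I_\varepsilon\subset I$, with $|I\setminus I_\varepsilon|\le C_I\gamma$, having the following property. For $\delta\in I_\varepsilon$ and $\eta=\eta_c(\delta)+\varepsilon$, there are an irrational multiple $q$ of $\pi$ and an analytic even function $U(\varphi)=-U(\varphi+\pi)$ such that the ground states of Eq.~(\ref{H}) are exactly the states concentrated on the configurations}
\begin{equation}
\vec S(x,y)=\Big(0,\ \pm\sqrt{1-U(qx+\varphi)^2},\ U(qx+\varphi)\Big),\qquad 0\le\varphi<2\pi,
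\label{gs}
\end{equation}
\emph{and their rotations by $90^\circ$ about the $z$ axis. In particular, no periodic configuration is a ground state. The profile, the energy and the wave number obey}
\begin{equation}
U=\sqrt{\frac{8\varepsilon}{\kappa}}\cos\varphi+O(\varepsilon^{3/2}),\qquad
\En_*=-\frac{2\varepsilon^2}{\kappa}+O(\varepsilon^3),\qquad
\delta=\delta_q-\frac{\varepsilon\,Q'(2q)}{\kappa\sin q}+O(\varepsilon^2).
\label{expansions}
\end{equation}
\emph{The constant $C_I$ depends only on $I$. The threshold on $\varepsilon$ and the error terms depend only on $I$ and $\gamma$.}\medskip

Since $\gamma$ is arbitrary, the fraction of couplings covered by Result 2 tends to one as the SRT line is approached. The derivation has three steps.

We first construct the profile. Take a compact interval $I'\subset(0,\pi)$ whose image under $q\mapsto\delta_q$ contains $I$ in its interior. Put $d_l=|e^{ilq}-1|$ and
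\begin{equation}
{\cal D}=\{q\in I':\ d_l\ge\gamma/l^2\ \text{for all}\ l\ge1\}.
\end{equation}
This set is compact, and its complement in $I'$ has measure $O(\gamma)$. Let $\sigma=\omega-\eta$, $R=\sqrt{1-U^2}$ and $G=1-R$, and denote the Fourier coefficients of $U$ and $G$ by $U_m$ and $G_m$. On functions of $\varphi$, a multiplier $\psi$ acts by $e^{im\varphi}\mapsto\psi(mq)e^{im\varphi}$. The energy of the configurations (\ref{gs}) is
\begin{equation}
\En_*=\sum_m\left[U_m^2\,\sigma(mq)+G_m^2\,Q(mq)\right].
\end{equation}
It is stationary with respect to the profile and to the wave number when
\begin{equation}
\sigma U=\Lambda U,\qquad QR=\Lambda R,\qquad
\Pi\equiv\sum_mm\left[U_m^2\,\sigma'(mq)+G_m^2\,Q'(mq)\right]=0,
\label{hull}
\end{equation}
where $\Lambda(\varphi)$ is a Lagrange multiplier. In Appendix \ref{B} we solve these equations for $U$ and $\delta=\delta(q,\varepsilon)$, for every $q\in{\cal D}$ and small $\varepsilon$. The solution satisfies Eq.~(\ref{expansions}), and $\delta(q,\varepsilon)-\delta_q$ has Lipschitz constant $O(\varepsilon^{1/2})$ on $\cal D$.

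The second step is the lower bound, proved in Appendix \ref{C}. At these couplings, \emph{every} state satisfies
\begin{equation}
\En-\En_*\ge c\,\X+\tfrac15X+(\vec M,(\Qm-Q)\vec M),\qquad c>0 .
\label{main}
\end{equation}
The three terms on the right are nonnegative. The quantity $\X$ vanishes only if, with probability one, $u(r)=U(p_j\cdot r+\varphi)$ for some $j$ and $\varphi$. In that case $X$ vanishes only if the direction of $\vec M$ is uniform. Since $G_2\ne0$, property (i) shows that the last term then vanishes only if $\vec M$ is perpendicular to $p_j$. Hence $\En_*$ is the minimum energy, and it is attained only by the stated configurations.

Finally we count the couplings. Extend $\delta(q,\varepsilon)-\delta_q$ from $\cal D$ to $I'$, keeping its supremum and its Lipschitz constant. For small $\varepsilon$, the extended map $q\mapsto\delta(q,\varepsilon)$ covers $I$ and has a Lipschitz constant that depends only on $I$. The image of $I'\setminus{\cal D}$ therefore has measure at most $C_I\gamma$. Result 2 follows with $I_\varepsilon=I\cap\delta({\cal D},\varepsilon)$.

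\section{Discussion and conclusions}

Results 1 and 2 describe the SRT of the model (\ref{H}) without any ansatz. The first gives the whole planar ferromagnetic phase. The second shows that, for most couplings just above it, straight Bloch stripes have lower energy than all other textures, including those with vortices, dislocations or domains of both orientations. This confirms the single mode character of the canted regime found in Ref.~\cite{PBSC}. The canting amplitude vanishes as $\varepsilon^{1/2}$, and the mean in-plane magnetization is $1-2\varepsilon/\kappa+O(\varepsilon^2)$.

The results also change that phase diagram in two ways. First, the half period $h=\pi/q$ is irrational on $I_\varepsilon$. Thus the phases of integer width occupy at most a vanishing fraction of the neighborhood of the SRT line. For $h>2$ we have $Q'(2q)>0$, and Eq.~(\ref{expansions}) gives the initial growth of $h$ with the anisotropy. Second, for $\delta\lesssim2$ the variational diagram passes directly from the planar ferromagnet to Ising stripes. We find a canted state immediately above the line for most $\delta>\delta_1$, including that range.

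Some couplings must be excluded from Result 2. At $\delta=\delta_{\pi/2}\simeq1.596$, the Ising stripes of width two contain only the wave vectors $\pm p_1$. They have energy $\eta_c-\eta$, which by Eq.~(\ref{LTbound}) is the minimum for all $\eta\ge\eta_c$. By analogy with other modulated systems \cite{Bak} one expects commensurate phases in the remaining gaps of $I_\varepsilon$, but we have not proved this. We have not estimated the admissible range of $\varepsilon$ either, and our results make no statement about the saturated regime. Finally, a periodic simulation cell cannot accommodate the states (\ref{gs}) exactly. This should be kept in mind when steps in the stripe width are read from simulations close to the SRT.

\appendix

\section{Lattice sums}
\label{A}

We use Ewald's representation $|r|^{-1}=\pi^{-1/2}\int_0^\infty t^{-1/2}e^{-t|r|^2}dt$. Let $\theta(k)=\sum_ne^{-tn^2+ikn}>0$ and $\Theta(k)=\theta(k_1)\theta(k_2)$.

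\emph{Property (i).} The in-plane dipolar tensor is minus the Hessian of $1/|r|$. Hence
\[
\Qm(k)=\delta(s_1+s_2)\mathbf 1+\frac1{2\sqrt\pi}\int_0^\infty t^{-1/2}\,[\mathsf A(k)-\mathsf A(0)]\,dt,
\]
where
\[
\mathsf A=\Theta\left[{\rm diag}\big(V(k_1),V(k_2)\big)+4t^2\,\nabla\ln\Theta\otimes\nabla\ln\Theta\right],\qquad V=2t+4t^2(\ln\theta)'' .
\]
By Poisson summation, $V(k)$ is the variance of $k+2\pi n$ with weights proportional to $e^{-(k+2\pi n)^2/4t}$, so it is positive. It is smallest at $k=0$, which is a special case of an inequality in Ref.~\cite{RS}. To see this directly, expand the addition formula for Jacobi theta functions \cite{WW},
\[
\vartheta_3(z+z')\,\vartheta_3(z-z')\,\vartheta_3(0)^2=\vartheta_3(z)^2\vartheta_3(z')^2+\vartheta_1(z)^2\vartheta_1(z')^2,
\]
to second order in $z'$. Since $\theta(k)=\vartheta_3(k/2)$, we get $V(k)>V(0)$ for $k\ne0$.

Therefore $\mathsf A(k)\ge\Theta(k)V(0)\mathbf 1$. This is Eq.~(\ref{Qdef}) with
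\[
{\cal C}(r)=\pi^{-1/2}\int_0^\infty t^{-1/2}V(0)\,e^{-t|r|^2}dt .
\]
The statements for $k_2=0$ are read off from $\mathsf A$. They imply $\sum_y{\cal C}(x,y)=\sum_y(|r|^{-3}-3y^2|r|^{-5})$ for $x\ne0$, and Poisson summation in $y$ turns this into $g_x$. In particular all moments of $\cal C$ are finite, and $Q$ is smooth. By reflection symmetry, $\cos k\cdot r$ can be replaced by $\cos k_1x\cos k_2y$ in Eq.~(\ref{Qdef}). The bound $1-\cos k_1x\cos k_2y\le x^2s_1+y^2s_2$ gives the first inequality in Eq.~(\ref{Qbounds}). The second follows from $g_x>0$.

\emph{Property (ii).} In the same way,
\[
\omega(k)=\eta_0+\delta(s_1+s_2)+\pi^{-1/2}\int_0^\infty t^{1/2}[\Theta(k)-\Theta(0)]\,dt .
\]
The range $t>1$ contributes a smooth function. For $t<1$ we apply Poisson summation. The only singular term comes from the zero reciprocal vector, and it equals $-\pi|k|$ up to a smooth function. Equation (\ref{axis}) follows from $\sum_y|r|^{-3}=2/x^2+b_x$.

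\emph{Property (iii).} Jacobi's product formula \cite{WW} reads $\theta(k)=\theta(0)f(1-\cos k)$, with
\[
f(s)=\prod_{n\ge1}(1-z_ns),\qquad z_n=\frac1{2\cosh^2[(n-\frac12)t]}<\frac12 .
\]
On $[0,2]$ the function $f$ is positive, decreasing and log-concave, and $f''>0$. Extend it to $[2,4]$ by $f(s)=f(2)f(s-2)$. The extension is convex, because log-concavity gives $f'(2)\le f(2)f'(0)$ for the left derivative at $s=2$.

Comparing factor by factor, $f(s_1)f(s_2)\ge f(s_1+s_2)$ for $s_1,s_2\in[0,2]$. If $s_1+s_2\le2$, the difference is at least $s_1s_2\,z_1^2\prod_{n\ge2}(1-2z_n)$. Integration over $t$ gives $\omega(k)\ge\Omega(s_1+s_2)$, with an excess of at least $cs_1s_2$ when $s_1+s_2\le2$. Here $\Omega$ is convex on $[0,4]$, and $\Omega''>0$ on $(0,2)$. Equality holds on the path $(0,0)\to(\pi,0)\to(\pi,\pi)$. By Eq.~(\ref{axis}), $\Omega'(1-\cos q)=\delta-\delta_q$. All the assertions in (iii) follow.

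\section{Construction of the incommensurate profile}
\label{B}

From now on $q\in{\cal D}$, and positive constants $c,C$ depend only on $I$ and $\gamma$. Put $a=(8\varepsilon/\kappa)^{1/2}$ and let $|\delta-\delta_q|\le A_*a^2$, with $A_*$ fixed below. Then
\begin{equation}
\sigma=L+\mu,\qquad \mu(\pm p_j)=-\varepsilon+O(a^4),
\label{mu}
\end{equation}
where $\mu$ is a linear combination of $1$ and $s_1+s_2$ with coefficients $O(a^2)$.

Let $\cal V$ be the space of real even functions with odd harmonics only. We use the submultiplicative norms $|f|_t=\sum_m|f_m|e^{t|m|}$, with $\frac12\le t\le1$. In this appendix $(f,g)$ is the average of $fg$ over $\varphi$.

With $\Lambda=(QR)/R$, the first two equations in (\ref{hull}) become $F(U)\equiv\sigma U-\Lambda U=0$. For $|U|_t=O(a)$, the second derivative of the map $F$ is $O(a)$. Its first derivative is the symmetric operator
\[
\Lin=\sigma-\Lambda+T(Q-\Lambda)T,\qquad T=U/R .
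\]
Translation covariance gives $\Lin U'=F'$, where primes on $U$ and $F$ denote $d/d\varphi$. Following Refs.~\cite{LM,dlL}, we use this approximate zero mode to set up a Newton iteration.

\emph{The linear problem.} Assume $|(U-a\cos\varphi)'''|_t\le a^{5/2}$. Call an even integer $l$ \emph{slow} if $d_l<\frac14\min(d_2,d_4)$. Two slow integers cannot differ by $2$ or $4$. By (iii), $L(mq)$ is comparable with $d_l^2$ if $m=l\pm1$ with $l$ slow, and it is at least $c$ for the other odd $m$. We parametrize $w\in{\cal V}$ as
\[
w={\cal I}(\alpha,\beta,z)=\alpha\cos\varphi+\beta\,U'/a+z .
\]
Here $\alpha$ is even, $\beta$ is odd, both have slow harmonics only, and $z\in\cal V$ contains the remaining odd harmonics. Since $U'/a=-\sin\varphi+O(a^{3/2})$, the map $\cal I$ and its transpose are bounded and have bounded inverses.

Regarding $\beta$ and $\tilde\beta$ as multiplication operators, we have
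\begin{equation}
\Lin(\beta U')=\beta F'+[\Lin,\beta]U',\qquad
(\tilde\beta U',\Lin\beta U')=(\tilde\beta\beta U',F')-\tfrac12\big(U',[[\Lin,\beta],\tilde\beta]U'\big).
\label{comm}
\end{equation}
Let $\cal M$ be the matrix ${\cal I}^T\Lin{\cal I}$ with the terms containing $F'$ in Eq.~(\ref{comm}) deleted. Let ${\cal M}_0$ be the matrix of the quadratic form
\[
(w_0,Lw_0)+\frac{\kappa a^2}8(\alpha,\alpha),\qquad w_0=\alpha\cos\varphi-\beta\sin\varphi+z .
\]
Let $\mathsf D$ be diagonal, with entries $(d_l^2+a^2)^{1/2}$ for $\alpha_l$, $d_l$ for $\beta_l$, and $1$ for $z_m$. The matrix ${\cal M}_0$ splits into blocks of size at most two, and $\mathsf D^{-1}{\cal M}_0\mathsf D^{-1}$ has a bounded inverse.

We claim that $\mathsf D^{-1}({\cal M}-{\cal M}_0)\mathsf D^{-1}=O(a^{1/2})$ in operator norm. The off-diagonal decay of each block is controlled by products of the norms of $T$, $\Lambda$ and derivatives of $U$. It is therefore enough to check the size of the blocks.
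\begin{enumerate}
\item The $\alpha z$ and $zz$ blocks of ${\cal M}-{\cal M}_0$ are $O(a^2)$, because $\Lin-L=O(a^2)$.
\item For the $\alpha\alpha$ block, use $\Lambda=-\frac14\kappa a^2\cos2\varphi+O(a^{7/2})$ and $T=a\cos\varphi+O(a^{5/2})$. The terms of order $a^2$ in $\Lin-L$ shift $l$ by $0$, $\pm2$ or $\pm4$, so they are diagonal on slow harmonics. The contributions of $\mu$, $-\Lambda$ and $TQT$ are $-\kappa a^2/16$, $\kappa a^2/16$ and $\kappa a^2/8$, up to $O(a^2d_l+a^4)$. This leaves an error $O(a^2d_l)$ on the diagonal and a remainder $O(a^{7/2})$.
\item The commutator of a Lipschitz multiplier with $e^{il\varphi}$ is $O(d_l)$. Since $L\sin\varphi=0$, the $\beta\alpha$ and $\beta z$ blocks differ from those of ${\cal M}_0$ by $O(a^{3/2}d_l)$.
\item The double commutator of $L$ with $e^{il\varphi}$ and $e^{il'\varphi}$ acts on $e^{im\varphi}$ through a second difference of $L$ at $mq$. By (ii) this is at most $Cd_ld_{l'}/d_m\le Cm^2d_ld_{l'}$: use smoothness if $d_l+d_{l'}<d_m/2$, and the Lipschitz bound otherwise. For the smooth multipliers $Q$ and $\mu/a^2$ the bound is $Cd_ld_{l'}$. Hence the $\beta\beta$ block differs from that of ${\cal M}_0$ by $O(a^{3/2}d_ld_{l'})$.
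\end{enumerate}
This proves the claim, so $\mathsf D^{-1}{\cal M}\mathsf D^{-1}$ has a bounded inverse. The Diophantine condition shows that $\mathsf D^{-1}$ has norm at most $Ca^{-1}s^{-2}$ from $|\cdot|_t$ to $|\cdot|_{t-s}$. For $f\in\cal V$, the function $w={\cal I}{\cal M}^{-1}{\cal I}^Tf$ therefore satisfies
\begin{equation}
|w|_{t-2s}\le Ca^{-2}s^{-4}|f|_t,\qquad |\Lin w-f|_{t-2s}\le Ca^{-3}s^{-5}|F|_t|f|_t .
\label{inverse}
\end{equation}
The second bound accounts for the deleted terms. If $F=0$, then $w$ is the unique solution of $\Lin w=f$ in $\cal V$.

\emph{Iteration.} Start from
\[
U^{(0)}=a\cos\varphi-\frac{\kappa a^3}{8L(3q)}\cos3\varphi,
\]
for which $|F|_1=O(a^5)$. Define $U^{(n+1)}=U^{(n)}+w$, with $w$ as above and $f=-F(U^{(n)})$. At step $n$ take $s=2^{-n}/24$ and $t_{n+1}=t_n-3s$, starting from $t_0=1$. For $E_n=a^{-3}|F(U^{(n)})|_{t_n}$, Eq.~(\ref{inverse}) and Taylor's formula give
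\[
E_{n+1}\le C\,2^{8n}E_n^2,\qquad |(U^{(n+1)}-U^{(n)})'''|_{t_{n+1}}\le Ca\,2^{7n}E_n .
\]
Since $E_0=O(a^2)$, the assumption on $U$ is preserved and the iteration converges. The limit solves $F(U)=0$, and $|(U-a\cos\varphi)'''|_{3/4}=O(a^3)$. It is continuous in $\delta$, because the convergence is uniform.

Now $G_{\pm2}=a^2/8+O(a^4)$ and $\sigma'(q)=(\delta-\delta_q)\sin q$. Therefore
\[
\Pi=\tfrac12a^2(\delta-\delta_q)\sin q+\tfrac1{16}a^4Q'(2q)+O(a^6),\qquad \En_*=-\tfrac1{32}\kappa a^4+O(a^6).
\]
Fix $A_*$ large. For small $a$, $\Pi$ takes opposite signs at $\delta=\delta_q\pm A_*a^2$. We choose one of its zeros as $\delta(q,\varepsilon)$. This gives Eqs.~(\ref{hull}) and (\ref{expansions}).

\emph{Dependence on $q$.} Consider two solutions $(q,\delta,U)$ and $(\hat q,\hat\delta,\hat U)$ with the same $\varepsilon$. If $|q-\hat q|\ge a$, the Lipschitz bound $O(a)$ for $\delta-\delta_q$ is immediate, since this difference is $O(a^2)$.

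Otherwise, put $\ell=|q-\hat q|+|\delta-\hat\delta|$ and $f=\hat U-U$, so that $|f|_{3/4}=O(a^2)$. Between the two solutions, $\sigma(mq)$ and $Q(mq)$ change by $O(|m|\ell)$. The value $\sigma(q)$ changes only by $O(a^2\ell)$, because $\omega(q)-\eta_c(\delta)$ vanishes to second order on the curve $\delta=\delta_q$. Thus $|F(\hat U)|_{5/8}\le Ca^3\ell$, where $F$ is taken at $(q,\delta)$. Equation (\ref{inverse}) gives
\[
|f|_{1/2}\le Ca\ell+Ca^{-1}|f|_{5/8}^2\le Ca\ell+Ca^{-1}|f|_{1/2}|f|_{3/4},
\]
and hence $|f|_{1/2}\le Ca\ell$. This interpolation argument is standard in KAM theory \cite{Zeh}.

Write $\Pi=2U_1^2(\delta-\delta_q)\sin q+\Pi_1$, where $\Pi_1=O(a^4)$. By (ii), $|\sigma'(mq)-\sigma'(m\hat q)|\le C|m|\ell/d_m$ for odd $m$. So $\Pi_1$ changes by $O(a^4\ell)$, and $U_1$ by $O(a\ell)$. The condition $\Pi=0$ then shows that $\delta-\delta_q$ changes by $O(a^2\ell)$. It follows that $\ell\le C|q-\hat q|$, which completes the Lipschitz bound.

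\section{Lower bound for arbitrary states}
\label{C}

We now prove Eq.~(\ref{main}). It is convenient to redefine $a=2U_1$, which changes $a$ by $O(a^3)$. Then
\begin{equation}
\varepsilon=\tfrac18\kappa a^2+O(a^4),\qquad \Lambda=-\tfrac14\kappa a^2\cos2\varphi+O(a^4),\qquad \En_*=-\tfrac1{32}\kappa a^4+O(a^6).
\label{leading}
\end{equation}
We fix an arbitrary state and put $\rho=|\vec M|$. No constant will depend on the state. By (iii), every fixed trigonometric polynomial $P$ that vanishes at $\pm p_1$ and $\pm p_2$ satisfies
\begin{equation}
\|Pf\|^2\le C(f,Lf).
\label{coerc}
\end{equation}

The plan is to attach to the given configuration a reference one, which looks locally like an exact solution but has a fluctuating phase. The terms linear in these fluctuations cancel because of Eq.~(\ref{hull}). What remains is positive already at leading order in $a$.

\emph{The reference configuration.} Define the local amplitudes $Z_j=P_ju$, where
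\[
P_j(k)=2\,\frac{(e^{ik_j}-1)(e^{ik_j}-e^{-iq})}{(e^{iq}-1)(e^{iq}-e^{-iq})} .
\]
The filter $P_j$ equals $2$ at $p_j$ and vanishes at the other three minima of $L$. Put
\[
D_1=\left|\frac{|Z_1|^2}{a^2}-1\right|+\frac{|Z_2|^2}{a^2},
\]
define $D_2$ by exchanging the indices, and let $D=\min(D_1,D_2)$. By the pigeonhole principle there is $t\in[\frac15,\frac14-a^{2/3}]$ such that
\begin{equation}
\Prob(t<D\le t+a^{2/3})\le Ca^{2/3}\,\Prob(D>\tfrac15).
\label{pigeon}
\end{equation}
A site has \emph{type} $j\in\{1,2\}$ if $D_j\le t$, and type $0$ if $D>t$. These cases are mutually exclusive. Their indicators are $\chi_1,\chi_2,\chi_0$.

On an exact solution of type $j$, the amplitude $Z_j$ follows the curve
\[
\Gamma(\varphi)=\sum_mP_1(mq)U_me^{im\varphi}=ae^{i\varphi}+O(a^3),
\]
where the error bound also holds for the derivative. At any site of type $j\neq0$ we can therefore write uniquely $Z_j=(1+\vartheta)\Gamma(\varphi)$, with $\vartheta>-1$. This defines the local phase $\varphi$. At such sites we set
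\[
\tilde u=U(\varphi),\qquad N=U(\varphi)-a\cos\varphi,\qquad\lambda=\Lambda(\varphi),
\]
and at sites of type $0$ we set $\tilde u=N=\lambda=0$. Finally, let
\[
\tilde\rho=\sqrt{1-\tilde u^2},\qquad v=u-N,\qquad w=u-\tilde u,\qquad \varrho=\rho-\tilde\rho,
\]
and
\begin{equation}
\X=(v,Lv)+a^2\|w\|^2+\E w^4+a^4\E\chi_0 .
\end{equation}
Since $|\varrho|\le C|w|(a+|w|)$, we have $\|\varrho\|^2\le C\X$.

\emph{Phase fluctuations.} Call a bond \emph{broken} if its ends have different types. To each bond $(r,r+e_i)$ we assign a number $\Delta_i$. It equals $1$ if the bond is broken, and $0$ if both ends have type $0$. If both ends have type $j\ne0$, it is $\nabla_i\varphi-p_j\cdot e_i$, reduced to $(-\pi,\pi]$. Put $J^2=\E(\Delta_1^2+\Delta_2^2)$. We claim that
\begin{equation}
a^4J^2\le Ca^{2/3}\X .
\label{J}
\end{equation}

Let $\zeta_i=P_iv=Z_i+O(a^3)$. Let $\bar\Delta$ and $\bar w$ be the maxima of $|\Delta_i|$ and $|w|$ over a fixed neighborhood of a site. If the site has type $j\neq0$, and $j'$ is the other orientation, then
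\[
P_j\tilde u=\Gamma(\varphi)+O(a\bar\Delta),\qquad P_{j'}\tilde u=O(a\bar\Delta),\qquad P_jN=\Gamma(\varphi)-ae^{i\varphi}+O(a^3\bar\Delta).
\]
Consequently,
\begin{equation}
a|\vartheta|+|Z_{j'}|\le C(\bar w+a\bar\Delta),\qquad \zeta_j=(1+\vartheta)ae^{i\varphi}+O(a^3|\vartheta|+a^3\bar\Delta).
\label{zeta}
\end{equation}
By Eq.~(\ref{coerc}), the differences $\zeta_j(r+e_i)-e^{ip_j\cdot e_i}\zeta_j(r)$ have mean square at most $C\X$. On an unbroken bond of type $j$, Eq.~(\ref{zeta}) shows that their modulus is at least $ca|\Delta_i|-C(a^2\bar w+a^3\bar\Delta)$. The unbroken bonds thus contribute at most $Ca^{-2}\X+Ca^4J^2$ to $J^2$.

On a broken bond, some $D_j$ crosses the value $t$. There are two possibilities. In the first, $D_j$ changes by more than $a^{2/3}$. Then $|\zeta_1|$ or $|\zeta_2|$ changes by at least $ca^{5/3}$, which has probability at most $Ca^{-10/3}\X$. In the second, one end of the bond satisfies $t<D\le t+a^{2/3}$. Here we use Eq.~(\ref{pigeon}), together with the bound $\Prob(D>\frac15)\le C(a^{-4}\X+J^2)$, which follows from Eq.~(\ref{zeta}) and the definition of $\X$. Altogether $J^2\le Ca^{-10/3}\X+Ca^{2/3}J^2$, and this proves Eq.~(\ref{J}).

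In particular, $\X=0$ implies $J=0$, $w=0$ and $\chi_0=0$. Then $u(r)=U(p_j\cdot r+\varphi)$ with probability one, as stated after Eq.~(\ref{main}).

\emph{Energy of the reference configuration.} Put $Y_{jm}=\chi_je^{im\varphi}$ for $j=1,2$. Then $\tilde u=\sum U_mY_{jm}$ and $1-\tilde\rho=\sum G_mY_{jm}$. Moreover,
\begin{equation}
\big\|\,|k-mp_j|\,Y_{jm}\big\|\le C(1+|m|)J .
\label{Y}
\end{equation}
Let $\psi$ be $\sigma$ or $\mu/a^2$ (with $m,n$ odd), or $Q$ (with $m,n$ even). Up to errors $O((1+|m|+|n|)^4J^2)$,
\begin{align}
(Y_{jm},\psi Y_{jn})&\simeq\frac{n\psi(mq)-m\psi(nq)}{n-m}\;\E Y_{j,n-m}\qquad(m\ne n),\label{off}\\
(Y_{jm},\psi Y_{jm})&\simeq\psi(mq)\,\E\chi_j+m\psi'(mq)\,\E[\chi_j(0)\chi_j(e_j)\Delta_j],\label{diag}\\
(Y_{1m},\psi Y_{2n})&\simeq0 .\label{cross}
\end{align}

To prove Eq.~(\ref{off}), let $l=n-m$, and let $A_0$ and $A_1$ be the averages of $\chi_j(0)\chi_j(e_j)e^{il\varphi(0)}$ and of the same quantity times $\Delta_j$. Evaluating $Y_{jl}$ at $0$ and at $e_j$, translation invariance gives
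\[
\E Y_{jl}\simeq A_0\simeq e^{ilq}(A_0+ilA_1).
\]
Also, $(Y_{jm},e^{ik_j}Y_{jn})\simeq e^{inq}(A_0+inA_1)$. Eliminating $A_1$ gives Eq.~(\ref{off}) for $\psi=e^{ik_j}$. It is trivial for $\psi=1$.

From a general $\psi$, subtract the linear combination of $1$ and $e^{ik_j}$ that agrees with it at $mp_j$ and $np_j$. Its coefficients are bounded, because $\psi$ is Lipschitz. The difference is Lipschitz and vanishes at both points, so it is bounded by $C|k-mp_j||k-np_j|/d_l$. The Schwarz inequality and Eq.~(\ref{Y}) finish the proof of Eq.~(\ref{off}).

Equation (\ref{cross}) follows by the same subtraction, since $Y_{1m}$ and $Y_{2n}$ have disjoint supports and overlap after one shift only on broken bonds. For $m=n=0$ use $|Q|\le C|k|^2$ instead. For Eq.~(\ref{diag}), subtract $\psi(mq)+\psi'(mq)\sin(k_j-mq)$. The transverse derivative of $\psi$ vanishes by symmetry. By (ii), the difference is then at most $C|k-mp_j|^2/d_m$, and the factor $1/d_m$ is absent for $\psi=Q$. The subtracted terms give Eq.~(\ref{diag}) directly.

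Now write
\begin{equation}
(u,\sigma u)+(\rho,Q\rho)=(v,Lv)+{\cal B}[u],\qquad
{\cal B}[u]=2(u,LN)-(N,LN)+(u,\mu u)+(\rho,Q\rho).
\label{Bdef}
\end{equation}
We evaluate ${\cal B}$ at $(\tilde u,\tilde\rho)$, keeping $N$ fixed. The result is the double Fourier sum for $(\tilde u,\sigma\tilde u)+(\tilde\rho,Q\tilde\rho)$, except that $\sigma$ is replaced by $\mu$ when $|m|=|n|=1$. This replacement does not change the values or the derivatives at $\pm p_j$. Every term now has a coefficient $O(a^4)$ that decays exponentially in $m$ and $n$.

Insert Eqs.~(\ref{off})--(\ref{cross}). For $l\ne0$, the total coefficient of $\E Y_{jl}$ is $2/(il)$ times the $l$th Fourier coefficient of
\[
U'\,\sigma U+R'\,QR=\Lambda\,(UU'+RR')=0 .
\]
The terms linear in $\Delta_j$ have the coefficient $\Pi=0$. Hence
\begin{equation}
{\cal B}[\tilde u]=\En_*(1-\E\chi_0)+O(a^4J^2).
\label{Bref}
\end{equation}

\emph{Expansion around the reference configuration.} Equations (\ref{hull}) and (\ref{Y}), with the Lipschitz bounds on the multipliers, give
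\[
\|LN+\mu\tilde u-\lambda\tilde u\|\le Ca^3J,\qquad \|Q\tilde\rho-\lambda\tilde\rho\|\le Ca^2J .
\]
Both $(u,\rho)$ and $(\tilde u,\tilde\rho)$ are unit vectors, so $2\tilde uw+2\tilde\rho\varrho=-w^2-\varrho^2$. Therefore
\[
{\cal B}[u]={\cal B}[\tilde u]+(w,(\mu-\lambda)w)+(\varrho,(Q-\lambda)\varrho)+O(a^2J\X^{1/2}).
\]
The term $(\varrho,\lambda\varrho)$ is $O(a^2\X)$. Next, $v-w=\tilde u-N$ contains only the $Y_{j,\pm1}$, so $(w,Lw)^{1/2}\le\X^{1/2}+CaJ$. By Eqs.~(\ref{mu}) and (\ref{coerc}), replacing $\mu$ by $-\varepsilon$ then costs $O(a\X+a^2J\X^{1/2})$. With Eqs.~(\ref{J}) and (\ref{Bref}) we obtain
\begin{equation}
(u,\sigma u)+(\rho,Q\rho)-\En_*=(v,Lv)+|\En_*|\,\E\chi_0-\E[(\varepsilon+\lambda)w^2]+(\varrho,Q\varrho)+O(a^{1/3}\X).
\label{scalar}
\end{equation}

\emph{Direction of the in-plane component.} Write $\vec M=\rho\vec\nu$ with $|\vec\nu|=1$, and define
\[
X_r=|\vec M(r)-\vec M(0)|^2-[\rho(r)-\rho(0)]^2=\rho(0)\rho(r)\,|\vec\nu(r)-\vec\nu(0)|^2,\qquad X=\E(X_{e_1}+X_{e_2}).
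\]
Then
\[
(\vec M,Q\vec M)-(\rho,Q\rho)=\frac\delta2X-\frac14\sum_{r\neq0}{\cal C}(r)\,\E X_r .
\]
Join $0$ to $r$ by a lattice path of $\ell=|x|+|y|$ bonds $b$. If $u^2\le\frac12$ along the path, then $X_r\le2\ell\sum_bX_b$. In every case, $X_r\le\ell\sum_b[X_b+(\nabla_b\rho)^2]$.

Call a bond \emph{large} if $u^2>a$ at one of its ends. On the other bonds $(\nabla_b\rho)^2\le a^2$. The probability that $u^2>\frac12$ somewhere on the path is at most $C\ell\,\E w^4$. Finally, by symmetry,
\[
\tfrac14\sum_r{\cal C}(r)\,\ell\,|x|=\tfrac18\sum_r{\cal C}(r)\,\ell^2\le\delta_0 .
\]
Since $\delta/2-2\delta_0>\frac15$, these bounds give
\[
(\vec M,Q\vec M)\ge(\rho,Q\rho)+\tfrac15X-\delta_0\sum_i\E[(\nabla_i\rho)^2\,1_{\rm large}]-Ca^2\X .
\]
Combining this with Eqs.~(\ref{Qbounds}) and (\ref{scalar}),
\begin{equation}
\En-\En_*\ge(v,Lv)+\E f+\tfrac15X+(\vec M,(\Qm-Q)\vec M)-Ca^{1/3}\X,
\label{almost}
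\end{equation}
where
\[
f=|\En_*|\chi_0-(\varepsilon+\lambda)w^2+\sum_i\left[\tfrac12(\delta-\delta_0)(\nabla_i\varrho)^2-\delta_0(\nabla_i\rho)^2\,1_{\rm large}\right].
\]

\emph{The local estimate.} It remains to show that
\begin{equation}
\tfrac12(v,Lv)+\E f\ge c\,\E[a^2w^2+w^4+a^4\chi_0]-Ca^2\X-Ca^4J^2 .
\label{local}
\end{equation}
For small $a$, Eqs.~(\ref{J}), (\ref{almost}) and (\ref{local}) imply Eq.~(\ref{main}).

Let $B$ be a square of side $n_0$ containing the origin, and let $B'$ be $B$ enlarged by four layers. Denote by $\bar f$ and $\bar g$ the averages over $B$ of $f$ and of $a^2w^2+w^4+a^4\chi_0$. With $\zeta_j$ evaluated at the origin, put
\[
u_0(r)={\rm Re}\sum_j\zeta_je^{ip_j\cdot r},\qquad \xi=\max_{B'}|v-u_0|,\qquad A=\max_{B'}|u| .
\]
By Eq.~(\ref{coerc}) there is $c_0>0$, depending on $n_0$, with $c_0\E\xi^2\le\frac12(v,Lv)$.

The mean of $\frac12\sum_i[\nabla_i(u_0^2/2)]^2$ over the whole lattice is
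\begin{equation}
\tfrac1{32}\left[(1-\cos2q)(|\zeta_1|^4+|\zeta_2|^4)+16(1-\cos q)|\zeta_1|^2|\zeta_2|^2\right].
\label{quartic}
\end{equation}
Note that $16(1-\cos q)\ge4(1-\cos2q)$. Also, by Eq.~(\ref{Qbounds}) and the numerical bounds on $\delta_0$ and $\delta_1$,
\[
(\delta-\delta_0)(1-\cos2q)\ge\tau\kappa,\qquad \tau=0.999 .
\]
The oscillating terms met below have nonzero wave vectors $q(m,n)$ with $|m|,|n|\le4$. Their averages over $B$ are $O(1/n_0)$ times their amplitudes. We first choose $n_0$ large enough to absorb these terms, then a large number $A_*'$, and finally $a$ small. All other errors may depend on $n_0$ and, in cases 2--4, on $A_*'$.

\emph{Case 1: $A\ge A_*'a$.} We have $\frac12(\delta-\delta_0)>\delta_0$, $\nabla_i\varrho=\nabla_i\rho+O(a^2)$ and $|\nabla_i(u^2)|\le2|\nabla_i\rho|$. Hence
\[
\bar f\ge c\sum_{B,i}[\nabla_i(u^2)]^2-Ca^2A^2 .
\]
Let $\xi_u=\xi+O(a^3)$ be defined like $\xi$, with $u$ in place of $v$. The function $A^2\xi_u^2+\sum_{B,i}[\nabla_i(u^2)]^2$ of the values of $u$ on $B'$ is continuous and homogeneous of degree four. By Eq.~(\ref{quartic}) it vanishes only at $u=0$. By compactness it is at least $cA^4$. Since $A\le1$, for large $A_*'$ we get
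\[
\bar f+c_0\xi^2\ge cA^4-Ca^2A^2\ge c'\bar g .
\]
In the remaining cases $A<A_*'a$, so there are no large bonds in $B'$.

\emph{Case 2: $B'$ contains a broken bond.} Then $\bar f$ and $\bar g$ are $O(a^4)$, and the event has probability $O(J^2)$. Its contribution is covered by the last term of Eq.~(\ref{local}).

\emph{Case 3: all sites of $B'$ have type $0$.} Then $w=v=u=u_0+O(\xi)$ and $\varrho=-u^2/2+O(a^4)$. Put $\alpha_j=|\zeta_j|^2/a^2$ and $z=\alpha_1+\alpha_2$. Up to an error $O(a^3\xi+a^6)$ and an oscillating part $O(a^4(1+z^2)/n_0)$, Eqs.~(\ref{leading}) and (\ref{quartic}) bound $\bar f$ below by
\[
\frac{\kappa a^4}{32}\left[(z-1)^2-(1-\tau)z^2+2\tau\alpha_1\alpha_2\right].
\]
The bracket is at least $c(1+z^2)$. If $|z-1|\ge0.1$, this follows from $(z-1)^2\ge z^2/121$. Otherwise, suppose that $\alpha_1\ge\alpha_2$. The condition $D>\frac15$ forces $\alpha_2>0.05$ and $\alpha_1>0.45$, and then $2\tau\alpha_1\alpha_2>0.04>(1-\tau)z^2$. Thus $\bar f\ge c\bar g-Ca^2\xi^2$.

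\emph{Case 4: all sites of $B'$ have type $1$} (type $2$ is identical). Let $\varphi$ and $\vartheta$ refer to the origin, and take $\bar\Delta$ over $B'$. Put
\[
W^2=a^2\vartheta^2+|\zeta_2|^2,\qquad \xi'=\xi+a\bar\Delta,\qquad \alpha_1=(1+\vartheta)^2,\qquad \alpha_2=|\zeta_2|^2/a^2 .
\]
The condition $D_1\le\frac14$ gives $W\le a$ and $\alpha_1>0.7$. By Eq.~(\ref{zeta}), on $B'$ we have
\begin{align*}
w&=w_0+O(\xi'+a^2W),& w_0&=a\vartheta\cos(qx+\varphi)+{\rm Re}\,\zeta_2e^{iqy},\\
\varrho&=\varrho_0+O(a\xi'+a^3W),& \varrho_0&=-\tfrac12w_0\,[2a\cos(qx+\varphi)+w_0].
\end{align*}
We replace $w$ and $\varrho$ by $w_0$ and $\varrho_0$, and we use the leading terms of Eq.~(\ref{leading}) with the phase $qx+\varphi$. This changes $\bar f$ by $O(a^2W\xi'+a^2\xi'^2+a^4W^2)$. The oscillating part of the result is $O(a^2W^2/n_0)$.

In the mean of $-(\varepsilon+\lambda)w_0^2$ the terms in $\vartheta^2$ cancel, leaving $-\kappa a^4\alpha_2/16$. The gradient term is computed as in Eq.~(\ref{quartic}), with $|\zeta_1|^4$ replaced by $a^4(\alpha_1-1)^2$ and $|\zeta_1|^2$ by $a^2\alpha_1$ in the mixed term. The total mean is at least
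\[
\frac{\kappa a^4}{32}\left[\tau(\alpha_1-1)^2+\tau\alpha_2^2+(4\tau\alpha_1-2)\alpha_2\right]\ge ca^2W^2 .
\]
Since $\bar g\le Ca^2(W^2+\xi'^2)$, we conclude that $\bar f\ge c\bar g-Ca^2\xi'^2$.

We now average over the four cases. Translation invariance gives $\E\bar f=\E f$, and likewise for $\bar g$. Since $a^2\E(\xi+a\bar\Delta)^2\le C(a^2\X+a^4J^2)$, we obtain Eq.~(\ref{local}). This completes the proof of Eq.~(\ref{main}) and of Result 2.

\end{document}
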